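\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\ki}{{\mathcal I}}
\newcommand{\kj}{{\mathcal J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\V}{V_{d,\delta}}
\newcommand{\tV}{\widetilde V_{d,\delta}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Hilbert functions of points and the Severi problem for nodal
hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Severi variety $\V$ of hypersurfaces of degree $d$ with exactly
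$\delta$ nodes in $\P^n$ or, more generally, in a smooth complex projective
variety of dimension $n\ge3$. We determine, up to a constant factor, the number
of nodes at which $\V$ ceases to be irreducible. Let $\kappa$ be the least
positive integer with $n\le\kappa!+2\kappa-1$, and let $d$ be large. For
$\delta\le c\,d^{\kappa}$ the variety $\V$ is irreducible, normal and of the
expected dimension. For $C\,d^{\kappa}\le\delta\le\lfloor d/3n\rfloor^n$ it has
components of different dimensions. The exponent $\kappa$ is at least $2$ and
grows like $\log n/\log\log n$, whereas earlier criteria were linear in $d$.
The proof is based on estimates for the Hilbert functions of the set of nodes
and of the associated scheme of double points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{The Severi problem for hypersurfaces}
Irreducible plane curves of given degree with a given number of nodes form a
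smooth family of the expected dimension, as Severi showed, and this family is
irreducible by a theorem of Harris \cite{Ha}. In higher dimension both
statements fail, and one asks for how many nodes they remain true.

Let $M$ be a smooth connected complex projective variety of dimension $n\ge3$,
and let $L$ be a very ample line bundle on $M$. The main example is $M=\P^n$,
$L=\ko(1)$. The \emph{Severi variety} $\V\subset|dL|$ parametrizes the
hypersurfaces with $\delta$ nodes and no other singular point. Its expected
codimension is $\delta$. The problem of deciding when $\V$ is irreducible is
posed for $\P^n$ as item (4) in the list of open questions with which the
monograph \cite{Ca} begins. It is the first case of the irreducibility problem
for equisingular families of hypersurfaces, cf.\ \cite{GLS2,GG}. For Severi
varieties on other threefolds see \cite{CG}.

The general sufficient conditions known to us are linear in $d$. Irreducibility
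is elementary for $\delta\le(d+1)/2$, because any $\delta$ double points then
impose independent conditions. By Shustin and Tyomkin \cite{ST} and by du
Plessis and Wall \cite{dPW}, for $M=\P^n$ and $d\ge5$ the variety $\V$ is
smooth of the expected dimension if
\begin{equation}\label{linear}
\delta<4d-4 .
\end{equation}
Kloosterman \cite{Kl} showed that for nodal surfaces of degree $d\ge 8$ the
$h^1$-vanishing behind this result fails at $\delta=4d-4$. Thus one cannot
expect to get beyond linear bounds by a vanishing theorem valid for all members
of $\V$. On the other hand, $\V$ is non-empty for values of $\delta$ of order
$d^n$.

\subsection*{A criterion with the optimal exponent}
Set
\begin{equation}\label{kappa}
\kappa=\kappa(n):=\min\,\{\,k\ge1\mid n\le k!+2k-1\,\}.
\end{equation}
We have $\kappa(n)\sim\log n/\log\log n$, and the first values are
\[
\begin{array}{c|ccccc}
n&3,4,5&6,\dots,11&12,\dots,31&32,\dots,129&130,\dots,731\\ \hline
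\kappa(n)&2&3&4&5&6
\end{array}
\]
We prove that $\V$ is irreducible, normal and of the expected dimension if
\begin{equation}\label{main}
1\le\delta\le\frac1{\kappa!}\Bigl(\frac{d}{42\,n^4}\Bigr)^{\kappa}
\end{equation}
(Theorem \ref{T1}). For $\P^n$ there is no further hypothesis; in general $d$
has to exceed a constant depending on $(M,L)$. Moreover, the nodes of a general
member are in general position, and the monodromy acts on them as the full
symmetric group.

The exponent in (\ref{main}) is optimal for \emph{every} pair $(M,L)$. Namely,
for large $d$ the variety $\V$ has components of different dimensions whenever
\begin{equation}\label{range}
C\,d^{\kappa}\le\delta\le\lfloor d/3n\rfloor^{\,n},
\end{equation}
with a constant $C=C(M,L)$ (Theorem \ref{T2}). Hence the least $\delta$ for
which $\V$ is reducible has the order $d^{\kappa(n)}$, and so has the least
$\delta$ for which its dimension exceeds the expected one. We do not determine
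the optimal constant factor.

\subsection*{Nodal surfaces and threefolds}
For surfaces in $\P^3$ the components of $\V$ are classified in degree $d\le4$,
and there are partial results for $d=5,6$, see \cite{Ca}. For large $d$,
Kloosterman \cite{Kl} found families of excessive dimension with a quadratic
number of nodes. They consist of surfaces tangent to a plane along a curve.
Condition (\ref{main}) shows that no such family has a subquadratic number of
nodes. For threefolds in $\P^4$, the classical family of those containing a
plane, with $(d-1)^2$ nodes, is minimal in the same sense. These two cases might
suggest the exponent $\lceil n/2\rceil$ in $\P^n$. By Theorem \ref{T2}, this is
wrong for $n=5$ and for all $n\ge7$.

\subsection*{The approach}
Let $\Sigma$ be the set of nodes, and let $\sigma(\Sigma)$ measure the failure
of the double points at $\Sigma$ to impose independent conditions on $|dL|$. The
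part of $\V$ where $\sigma=0$ is irreducible. To see that it is dense, it is
enough to show that a family of sets of nodes with $\sigma>0$ has codimension
greater than $\sigma$ in $M^\delta$. For plane curves, such a comparison was
made by Barkats \cite{Ba} and by Greuel, Lossen and Shustin \cite{GLS1}. They
use Davis' theorem on the Castelnuovo function to place many singular points on
a curve of small degree.

In higher dimension we work with equations instead of subvarieties. Let
$k=\kappa-1$. If $\delta$ is small compared with $d^{k+1}$, then $\Sigma$ splits
into pieces, each of which satisfies $n-k$ equations of small degree with
independent differentials. Let $h$ be the sum of the Hilbert functions of the
pieces in degree $d$. After discarding the points which do not contribute to
$\sigma$, we show that, up to small errors,
\begin{itemize}
\item the double points impose at least $(n-k+1)h$ conditions,
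\item the set $\Sigma$ depends on at most $kh$ parameters,
\item $h\ge\delta/k!$\,.
\end{itemize}
So the corresponding hypersurfaces have codimension at least about
$(n-2k+1)\delta/k!$ in $|dL|$. This exceeds $\delta$ exactly when
$n\ge k!+2k$, which explains (\ref{kappa}).

\subsection*{Distribution of the material}
Section \ref{S1} contains the estimates for Hilbert functions. In Section
\ref{S2} we state the main results and construct the reducible Severi varieties.
The codimension estimate is proved in Section \ref{S3}, and the irreducibility
theorem in Section \ref{S4}.

\subsection*{Definitions and notations}
A \emph{node} is a singular point at which the Hessian of a local equation is
non-degenerate. We put $\ell_d:=\dim|dL|$. By a general projection we fix an
embedding
\[
M\subset\P^N,\qquad N\le2n+1,\qquad \ko_{\P^N}(1)|_M=L .
\]
Let the ideal of $M$ be generated in degrees $\le m$, and set $b:=(N-n)m$. For
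$(\P^n,\ko(1))$ we take $N=n$ and $b=0$. We always assume that the forms of
degree $d$ on $\P^N$ restrict onto $H^0(M,dL)$. This holds for large $d$.

For a subscheme $Z\subset\P^N$ we denote by $h_Z(t)$ its Hilbert function, that
is, the number of conditions imposed by $Z$ on forms of degree $t$. If $Z$ is
finite, we often choose an affine chart $\A^N\supset Z$ and identify these forms
with polynomials of degree $\le t$. For a finite set $\Sigma\subset M$, let
$2\Sigma\subset M$ be the scheme given by the square of the ideal of $\Sigma$ in
$M$. The \emph{superabundance} of $\Sigma$ is
\[
\sigma(\Sigma):=(n+1)|\Sigma|-h_{2\Sigma}(d)\ \ge0 .
\]
Finally, $M^{(\delta)}\subset M^\delta$ is the open set of tuples of distinct
points. A tuple and its underlying set are denoted by the same letter.

\section{Zero-dimensional schemes}\label{S1}

\subsection{Sets of nodes and their superabundance}
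In $|dL|\times M^{(\delta)}$ consider the scheme of all
$(X,p_1,\dots,p_\delta)$ such that the $1$-jet of the equation of $X$ vanishes
at each $p_i$. Locally it is given by $(n+1)\delta$ equations. Let $\tV$ be the
open subscheme where the $p_i$ are nodes and $X$ is smooth elsewhere. The
symmetric group acts freely on $\tV$, and the quotient is $\V$ with its usual
scheme structure.

\begin{proposition}\label{basic}
\begin{enumerate}
\item[(a)] The germ of $\V$ at $X$ is the intersection of $\delta$ smooth
hypersurface germs $\Delta_1,\dots,\Delta_\delta\subset(|dL|,X)$. Here
$\Delta_i$ consists of the members with a singular point near the $i$-th node of
$X$. In particular, all components of $\V$ have dimension at least
$\ell_d-\delta$.
\item[(b)] The open subscheme $\widetilde V^0\subset\tV$ given by
$\sigma(\Sing X)=0$ is either empty, or it is smooth and irreducible of
dimension $\ell_d-\delta$ and dominates $M^{(\delta)}$.
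\end{enumerate}
\end{proposition}

\begin{proof}
(a) Trivialize $L$ near a node $p$. A section $f$ close to the equation of $X$
has a unique critical point $p(f)$ near $p$, and this point is non-degenerate.
The differential of $f\mapsto f(p(f))$ is the evaluation at $p$, which is
non-zero. Away from the nodes, a hypersurface close to $X$ is smooth.

(b) $\widetilde V^0$ is open in a bundle of projective spaces of dimension
$\ell_d-(n+1)\delta$ over the open subset $\{\sigma=0\}$ of $M^{(\delta)}$.
\end{proof}

We shall need only one property of sets of nodes.

\begin{definition}
A finite set $\Sigma\subset M$ is \emph{$t$-isolated} if the forms of degree $t$
vanishing on $\Sigma$ have finitely many common zeros in $\P^N$, and their
differentials span $T_p^*M$ at every $p\in\Sigma$.
\end{definition}

Every subset of a $t$-isolated set is $t$-isolated.

\begin{lemma}\label{isolated}
For $X\in\V$ the set $\Sing X$ is $(d+b)$-isolated.
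\end{lemma}

\begin{proof}
Let $X$ be cut out on $M$ by a form $F$ of degree $d$, and let $g_1,\dots,g_r$
be generators of degree $\le m$ of the ideal of $M$. Consider $F$, the $g_j$,
and those minors of order $N-n+1$ of the Jacobian matrix of $(F,g_1,\dots,g_r)$
which involve the row of $F$. These forms have degree at most $d+b$, and their
common zero set is $\Sing X$. In $\ko_{M,p}$ they generate the Tjurina ideal of
$X$, which is the maximal ideal if $p$ is a node.
\end{proof}

\subsection{Growth of the Hilbert function and separation of points}
The first lemma is a weak form of Macaulay's bound.

\begin{lemma}\label{growth}
Let $S\subset\P^N$ be a finite set, and let $0\le s\le t$, $t\ge1$. Then
\[
h_S(t)-h_S(s)\le N\,\frac{t-s}{t}\,|S| .
\]
\end{lemma}

\begin{proof}
Fix an initial ideal of the ideal of $S$. Then $h_S(j)$ is the number of
monomials of degree $j$ outside this ideal. Let each such monomial $x^\alpha$ of
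degree $j+1$ give the weight $\alpha_i$ to its divisor $x^\alpha/x_i$, for
$0\le i\le N$. It gives away the total weight $j+1$, and a monomial of degree
$j$ receives at most $j+N+1$. Hence
\[
h_S(j+1)\le\tfrac{j+N+1}{j+1}\,h_S(j)\le\bigl(\tfrac{j+2}{j+1}\bigr)^Nh_S(j).
\]
It follows that $h_S(s)\ge(s/t)^Nh_S(t)\ge\bigl(1-N\frac{t-s}t\bigr)h_S(t)$.
Finally, $h_S(t)\le|S|$.
\end{proof}

A form \emph{separates} a point $p\in\Sigma$ if it vanishes on
$\Sigma\setminus\{p\}$ but not at $p$. The next lemma rests on the Rado--Horn
theorem \cite{Ho}: a finite family of vectors is a union of $q$ linearly
independent subfamilies if $|T|\le q\cdot\dim\operatorname{span}T$ for all
subfamilies $T$. Partition theorems of this kind were applied to interpolation
problems by Nagel and Trok \cite{NT}.

\begin{lemma}\label{separation}
Let $\Sigma\subset\P^N$ be a non-empty finite set and $s\ge1$. Then some point
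of $\Sigma$ is separated by a form of degree at most $4s|\Sigma|/h_\Sigma(s)$.
\end{lemma}

\begin{proof}
Regard the points of $\Sigma$ as non-zero linear functionals on the forms of
degree $s$. A subset $A$ spans a space of dimension $\rho(A):=h_A(s)$. Call $A$
a \emph{flat} if it contains all points of $\Sigma$ lying in this space. Choose
a flat $A\ne\Sigma$ which minimizes
\[
\mu:=\frac{|\Sigma\setminus A|}{\rho(\Sigma)-\rho(A)} .
\]
Since the empty set is a flat, $1\le\mu\le|\Sigma|/h_\Sigma(s)$. Every flat $A'$
satisfies $|\Sigma\setminus A'|\ge\mu(\rho(\Sigma)-\rho(A'))$. Therefore
\begin{equation}\label{flat}
|A'\setminus A|\le\mu\,\bigl(\rho(A')-\rho(A)\bigr)\qquad
\text{for all flats }A'\supset A.
\end{equation}

Take $p\in\Sigma\setminus A$, and let $A_1$ be the flat spanned by $A$ and $p$.
Then $|A_1\setminus A|\le\mu$. Modulo the span of $A_1$, a non-empty set
$T\subset\Sigma\setminus A_1$ spans a space of some dimension $r\ge1$. Applied
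to the flat spanned by $A_1\cup T$, (\ref{flat}) gives
$|T|\le\mu(r+1)\le2\mu r$. By the Rado--Horn theorem, $\Sigma\setminus A_1$ is a
union of $\lceil2\mu\rceil\le3\mu$ sets $T_j$, each of which is linearly
independent modulo the span of $A_1$.

It follows that $p$ is not in the span of $A\cup T_j$. So there is a form of
degree $s$ which vanishes on $A\cup T_j$ but not at $p$. Multiply these forms
and, for each point of $A_1\setminus A$ other than $p$, a linear form vanishing
at that point but not at $p$. The product separates $p$ and has degree at most
$3\mu s+\mu\le4\mu s$.
\end{proof}

\subsection{Subsets of complete intersections}
We need a lower bound for the Hilbert function of a subset of a complete
intersection. It is a consequence of the Eisenbud--Green--Harris conjecture
\cite{EGH}, of which a proof in characteristic zero is given in the recent
preprint \cite{OA}, and we claim no novelty for it. We include a short proof
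which does not depend on the results of \cite{OA}. The device of commuting
linear forms with non-commutative coefficients comes from that work. For our
purpose matrix coefficients suffice, and they are provided by the classical
linear matrix factorizations, cf.\ \cite{BH}.

\begin{lemma}\label{ci}
Let $\Sigma\subset\P^N$ be a finite set contained in a zero-dimensional complete
intersection of type $(a_1,\dots,a_N)$. Put
$B:=\{\alpha\in\Z^N\mid0\le\alpha_i<a_i\}$ and
$B_t:=\{\alpha\in B\mid\alpha_1+\dots+\alpha_N\le t\}$. Then
\[
h_\Sigma(t)\ge|\Sigma|\cdot|B_t|/|B|\qquad\text{for all }t\ge0 .
\]
\end{lemma}

\begin{proof}
Let the hyperplane $x_0=0$ miss the complete intersection. Setting $x_0=0$ in
the ideal of $\Sigma$, we obtain an ideal $J\subset R:=\C[x_1,\dots,x_N]$. It
contains a regular sequence $f_1,\dots,f_N$ of degrees $a_1,\dots,a_N$, and
$\dim(R/J)_j=h_\Sigma(j)-h_\Sigma(j-1)$.

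\smallskip\noindent{\it Step 1.}
For a form $f\in R$ of degree $a\ge1$ there is a square matrix $Y$ of linear
forms with $Y^a=f\cdot\mathrm{Id}$. Indeed, write $f=l_1^a+\dots+l_r^a$ with
linear forms $l_j$. Let $\omega$ be a primitive $a$-th root of unity, and let
$U,U'$ be $a\times a$ matrices with $U^a=U'^a=\mathrm{Id}$ and
$U'U=\omega UU'$ (a diagonal matrix and a cyclic shift). The matrices
$E_j:=U^{\otimes(j-1)}\otimes U'\otimes\mathrm{Id}^{\otimes(r-j)}$ satisfy
$E_j^a=\mathrm{Id}$ and $E_iE_j=\omega E_jE_i$ for $i<j$. By the $q$-binomial
theorem at $q=\omega$, the matrix $Y:=\sum l_jE_j$ has the required property.

We apply this to each $f_i$ and let the resulting matrices act on different
factors of a tensor product. This gives \emph{commuting} matrices
$Y_1,\dots,Y_N$ of linear forms, of some size $\nu$, with
$Y_i^{a_i}=f_i\cdot\mathrm{Id}$.

\smallskip\noindent{\it Step 2.}
Make $R^{\oplus\nu}$ a graded module over $R':=\C[y_1,\dots,y_N]$ by letting
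$y_i$ act as $Y_i$. The elements $y_i^{a_i}$ form a regular sequence on this
module, with a quotient of finite length. So the module is finitely generated
and of depth $N$, hence free. Its Hilbert series shows that it is isomorphic to
$R'^{\oplus\nu}$, with generators in degree $0$.

Now $J^{\oplus\nu}$ is a graded $R'$-submodule containing
$y_i^{a_i}R'^{\oplus\nu}$ for all $i$. Its initial module with respect to a
monomial order is a direct sum of $\nu$ monomial ideals, each of which contains
all $y_i^{a_i}$. The exponents of the monomials outside these ideals form
subsets $D_1,\dots,D_\nu\subset B$, which are downward closed for the
componentwise order. We have
\[
\nu\,h_\Sigma(t)=\sum_j|D_j\cap B_t|,\qquad\nu\,|\Sigma|=\sum_j|D_j| .
\]
By the Harris--FKG inequality \cite{FKG}, two downward closed subsets $D,D'$ of
a finite product of chains $B$ satisfy $|D\cap D'|\cdot|B|\ge|D|\cdot|D'|$. We
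take $D=D_j$ and $D'=B_t$, and sum over $j$.
\end{proof}

In the next two statements, $k$ and $e$ are integers with $1\le k<n$ and
$e\ge1$, and $\Sigma\subset M$ is a finite set with
\begin{equation}\label{few}
|\Sigma|<\binom{e+k+1}{k+1}.
\end{equation}

\begin{corollary}\label{lower}
If $\Sigma$ satisfies (\ref{few}) and is $(d+b)$-isolated, and if $Ne\le d$,
then
\[
h_\Sigma(d)\ge\frac{|\Sigma|}{k!}\Bigl(\frac{d-Ne}{d+b}\Bigr)^k .
\]
\end{corollary}

\begin{proof}
By Noether normalization, a variety of dimension $k+1$ imposes at least
$\binom{e+k+1}{k+1}$ conditions on forms of degree $e$. So the common zero set
of the forms of degree $e$ through $\Sigma$ has dimension at most $k$, and $N-k$
general such forms cut out a scheme of dimension $k$. Adding $k$ general forms
of degree $d+b$ through $\Sigma$, we obtain a zero-dimensional complete
intersection containing $\Sigma$.

In Lemma \ref{ci} we now have $|B|=e^{N-k}(d+b)^k$. The set $B_d$ contains every
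$\alpha\in\Z_{\ge0}^N$ whose first $N-k$ coordinates are less than $e$ and whose
last $k$ coordinates have sum at most $d-Ne$. Hence
$|B_d|\ge e^{N-k}(d-Ne)^k/k!$.
\end{proof}

\subsection{A decomposition of finite sets}
The auxiliary scheme of dimension $k$ in the last proof may be singular at the
points of $\Sigma$. To get equations with independent differentials, we
decompose $\Sigma$. The first step below is the minimal degree argument known
from the joints problem \cite{KSS,Qu}. We have no useful bound for the number of
pieces, so it is essential that the degree shifts in (b) and (c) do not depend
on it.

\begin{lemma}\label{decomp}
Let $\Sigma\subset M\cap\A^N$ satisfy (\ref{few}). Then there is a partition
$\Sigma=S_1\sqcup\dots\sqcup S_r$ such that, with
$H(t):=\sum_ih_{S_i}(t)$, the following holds.
\begin{enumerate}
\item[(a)] For each $i$ there are polynomials $F_{i,1},\dots,F_{i,n-k}$ of
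degree $\le e$ which vanish on $S_i$ and have linearly independent differentials
in $T_p^*M$ at every $p\in S_i$.
\item[(b)] $h_\Sigma(t)\le H(t)\le h_\Sigma(t+Ne)$ for all $t\ge0$.
\item[(c)] $h_{2\Sigma}\bigl(t+(2N+1)e\bigr)\ge(n-k+1)\,H(t)$ for all $t\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1.} Let $\emptyset\ne S\subset\Sigma$. For $p\in S$ let
$K_p\subset\C^N$ be the common kernel of the differentials at $p$ of all
polynomials of degree $\le e$ vanishing on $S$. We claim that $\dim K_p\le k$
for some $p\in S$.

Otherwise a general linear map $u:\C^N\to\C^{k+1}$ satisfies $u(K_p)=\C^{k+1}$
for all $p\in S$. Let $P\ne0$ be a polynomial of minimal degree vanishing on
$u(S)$. It is not constant, and $\deg P\le e$ by (\ref{few}). The differential
of $P\circ u$ at $p$ vanishes on $K_p$. Hence all partial derivatives of $P$
vanish on $u(S)$. One of them is non-zero, which contradicts the minimality.

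\smallskip\noindent{\it Step 2.} Suppose that $S_1,\dots,S_{i-1}$ have been
constructed, and that their complement $S$ in $\Sigma$ is not empty. By Step 1
there are $N-k$ polynomials of degree $\le e$ vanishing on $S$ such that some
maximal minor $G_i$ of their Jacobian matrix does not vanish identically on $S$.
Put $S_i:=\{p\in S\mid G_i(p)\ne0\}$.

At $p\in S_i$ the common kernel of the $N-k$ differentials has dimension $k$, so
their restrictions to $T_pM$ have rank at least $n-k$. Therefore $n-k$ general
linear combinations of our polynomials satisfy (a). The process ends after
finitely many steps, and by construction
\begin{equation}\label{triangular}
\deg G_i\le Ne,\qquad G_i\text{ has no zero on }S_i,\qquad
G_i|_{S_j}=0\ \text{ for }j>i .
\end{equation}

\smallskip\noindent{\it Step 3.} The first inequality in (b) is clear. Let $U_i$
be a space of polynomials of degree $\le t$ which has dimension $h_{S_i}(t)$ and
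restricts injectively to $S_i$. Suppose that $\sum_iG_iA_i$ vanishes on
$\Sigma$, where $A_i\in U_i$. Restricting successively to
$S_r,S_{r-1},\dots,S_1$ and using (\ref{triangular}), we find that all $A_i$ are
zero. This proves (b).

Next, suppose that
\[
\sum_{i=1}^rG_i^2\Bigl(A_{i,0}+\sum_{j=1}^{n-k}A_{i,j}F_{i,j}\Bigr),
\qquad A_{i,j}\in U_i,
\]
vanishes on $2\Sigma$. On $2S_r$ the terms with $i<r$ vanish, and $G_r$ is a
unit. So the $r$-th bracket vanishes on $2S_r$. Its values on $S_r$ give
$A_{r,0}=0$. By (a), its differentials then give $A_{r,j}=0$ for all $j$.
Continuing with $S_{r-1},\dots,S_1$, we see that all $A_{i,j}$ are zero. The sum
has degree at most $t+(2N+1)e$, and (c) follows.
\end{proof}

\subsection{Families with constant Hilbert function}

\begin{lemma}\label{moving}
Let $S(\tau)\subset\A^N$ be a holomorphic family of tuples of distinct points,
with $\tau\in(\C,0)$, such that $h_{S(\tau)}(t)$ is constant. Let $v_p$ be the
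velocity of the point $p\in S:=S(0)$. If a polynomial $F$ of degree $\le t$
vanishes on $S$, then the function $p\mapsto dF_p(v_p)$ on $S$ is the
restriction of a polynomial of degree $\le t$.
\end{lemma}

\begin{proof}
The evaluation of polynomials of degree $\le t$ on $S(\tau)$ has constant rank,
so its kernels form a vector bundle. Hence $F$ extends to a holomorphic family
$F_\tau$ of polynomials of degree $\le t$ with $F_\tau|_{S(\tau)}=0$.
Differentiation at $\tau=0$ gives $dF_p(v_p)=-\dot F_0(p)$.
\end{proof}

\section{Irreducibility}\label{S2}

\subsection{Severi varieties on a smooth projective variety}
With $\kappa$ as in (\ref{kappa}), we fix
\[
k:=\kappa-1,\qquad\eps:=\frac1{42\,n^4}.
\]
Since $n\ge3$, we have $k\ge1$, and the minimality of $\kappa$ gives
\begin{equation}\label{nk}
n\ge k!+2k .
\end{equation}
Choose $d_0=d_0(M,L)$ such that for all $d\ge d_0$ we have $b\le\eps d$ and the
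forms of degree $d$ restrict onto $H^0(M,dL)$. For $(\P^n,\ko(1))$ we may take
$d_0=1$. The following estimate is proved in Section \ref{S3}.

\begin{proposition}\label{key}
Let $d\ge d_0$, and let $\delta$ satisfy (\ref{main}). Let
$W\subset M^{(\delta)}$ be an irreducible locally closed subvariety whose
members are $(d+b)$-isolated and have the same superabundance $\sigma>0$. Then
\[
n\delta-\dim W>\sigma+\frac d{4n}.
\]
\end{proposition}

It leads to our main result.

\begin{theorem}\label{T1}
Let $M$ be a smooth connected complex projective variety of dimension $n\ge3$,
let $L$ be very ample, and let $d\ge d_0(M,L)$. If
\[
1\le\delta\le\frac1{\kappa!}\Bigl(\frac d{42\,n^4}\Bigr)^\kappa,
\]
then the following holds.
\begin{enumerate}
\item[(a)] $\V$ is non-empty and irreducible, of codimension $\delta$ in $|dL|$.
\item[(b)] $\V$ is a normal local complete intersection. It is smooth outside a
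closed subset of codimension greater than $d/4n$.
\item[(c)] A general set of $\delta$ points of $M$ is the set of nodes of a
member of $\V$. The monodromy group of the nodes over $\V$ is the full symmetric
group.
\end{enumerate}
\end{theorem}

\noindent{\it Method of proof.} Proposition \ref{key} implies that the
complement of the smooth irreducible variety $\widetilde V^0$ in $\tV$ has less
than the expected dimension. It therefore contains no component of $\tV$. The
details are given in Section \ref{S4}.

\subsection{Hypersurfaces in projective space}

\begin{corollary}
Let $n\ge3$, and let $d,\delta$ be positive integers satisfying (\ref{main}).
Then the hypersurfaces of degree $d$ in $\P^n$ with exactly $\delta$ nodes form
an irreducible, normal and unirational variety of dimension
$\binom{d+n}n-1-\delta$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{T1} with $d_0=1$. The variety $\widetilde V^0$ dominates
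$\V$. It is rational, being open in the projectivization of a vector bundle over
an open subset of $(\P^n)^\delta$.
\end{proof}

\subsection{Comments and examples}
We now show that the exponent $\kappa$ cannot be raised for any $(M,L)$. Note
that $\kappa<n$ by (\ref{nk}), so the range (\ref{range}) is not empty for large
$d$.

\begin{theorem}\label{T2}
Let $(M,L)$ be as in Theorem \ref{T1}. There are constants $C$ and $d_1$ such
that for $d\ge d_1$ and
\[
C\,d^\kappa\le\delta\le\lfloor d/3n\rfloor^{\,n}
\]
the variety $\V$ has a component of codimension $\delta$ in $|dL|$ and a
component of smaller codimension. If $4\le n<\kappa!+2\kappa-1$, the lower bound
may be replaced by $(L^n)(d-1)^\kappa\le\delta$.
\end{theorem}

The following lemma allows us to add nodes to a given hypersurface.

\begin{lemma}\label{add}
Let $0\ne x\in H^0(L)$, $Z:=\{x=0\}$ and $f_0\in H^0(dL)$. Let
$s:=\lfloor d/3n\rfloor\ge1$ and $0\le\delta'\le s^n$. Then there is a
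$g\in H^0((d-3)L)$ such that the hypersurface $f_0+x^3g=0$ has exactly $\delta'$
singular points outside $Z$. All of them are nodes, and they form a set $T$ with
$\sigma(T)=0$.
\end{lemma}

\begin{proof}
Embed $M\setminus Z$ into an affine space by the functions $y/x$,
$y\in H^0(L)$, and trivialize $dL$ by $x^d$. Every polynomial of degree
$\le d-3$ then represents a section of the form $x^3g$. Choose a linear
projection $u=(u_1,\dots,u_n):M\setminus Z\to\A^n$ which is dominant. A general
grid $\Gamma=\Gamma_1\times\dots\times\Gamma_n$ with $|\Gamma_i|=s$ lies in its
image. Let $T$ consist of $\delta'$ points of $M\setminus Z$ lying over distinct
points of $\Gamma$.

For every $q\in M\setminus Z$ there is a polynomial $E_q$ of degree at most
$n(s-1)+1$ which vanishes on $T\setminus\{q\}$ but not at $q$. If
$u_i(q)\notin\Gamma_i$ for some $i$, take $\prod_{c\in\Gamma_i}(u_i-c)$. If
$u(q)\in\Gamma$, take
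\[
\prod_{i=1}^n\ \prod_{c\in\Gamma_i\setminus\{u_i(q)\}}(u_i-c),
\]
and multiply it by one more linear factor if a point of $T\setminus\{q\}$ lies
over $u(q)$. For $q\in T$ this extra factor does not occur.

We have $3n(s-1)+2\le d-3$. So the products of $E_p^3$, $p\in T$, with
polynomials of degree $\le2$ allow us to prescribe the $2$-jets of $x^3g$ along
$T$ arbitrarily. Thus $\sigma(T)=0$. Moreover, the sections $f_0+x^3g$ singular
along $T$ form a non-empty affine space, whose general member has nodes at $T$.
The direction space of this affine space contains $E_q^2$ for all
$q\notin T\cup Z$, so it has no base point outside $T\cup Z$. By Bertini's
theorem the general member is smooth there.
\end{proof}

Adding $x^3g$ does not change the $2$-jets at the points of $Z$. Taking for
$f_0$ the equation of a smooth hypersurface, we obtain
\begin{equation}\label{nonempty}
\widetilde V^0\ne\emptyset\qquad\text{for }
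1\le\delta\le\lfloor d/3n\rfloor^{\,n}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
A component of codimension $\delta$ exists by (\ref{nonempty}) and Proposition
\ref{basic}(b). We construct a larger one. For $M=\P^3$ the family $\Lambda$
below is the one studied in \cite{Kl}. Put $D:=L^n$, and let $d$ be large.

\smallskip\noindent{\it Step 1.} We define integers $j$ and $a$ as follows.
\begin{itemize}
\item If $n=3$, let $j:=1$ and $a:=\lfloor d/2\rfloor$.
\item If $4\le n<\kappa!+2\kappa-1$, let $j:=\kappa$ and $a:=1$.
\item If $n=\kappa!+2\kappa-1$, let $j:=\kappa$, and let $a$ be a large constant
which will be fixed in Step 2.
\end{itemize}
We always have $n\ge2j$. For $j\le2$ this is clear, and for $j\ge3$ it follows
from (\ref{nk}). In the first and the third case we even have $n>2j$.

Choose general sections $y_1,\dots,y_{n-j-1}\in H^0(L)$ and
$y_{n-j}\in H^0(aL)$, and write $a_i$ for the degree of $y_i$. Then
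$a_1=\dots=a_j=1$. The common zero set $Y$ of all $y_i$ is smooth, of dimension
$j$ and degree $aD$. Consider
\[
f_0=\sum_{i=1}^jy_iG_i+\sum_{i=j+1}^{n-j}y_i^2w_i
\]
with general $G_i\in H^0((d-1)L)$ and $w_i\in H^0((d-2a_i)L)$. By Bertini's
theorem, $\{f_0=0\}$ is smooth outside $Y$. Its singular points on $Y$ are the
\[
\delta_0:=aD(d-1)^j
\]
common zeros of $G_1,\dots,G_j$. At such a point the $y_i$ and the $G_i$
together form local coordinates, and the $w_i$ do not vanish. So it is a node.
In all cases $\delta_0\le Cd^\kappa$ with $C$ independent of $d$.

Let $\delta_0\le\delta\le\lfloor d/3n\rfloor^n$ and $Z:=\{y_1=0\}\supset Y$. By
Lemma \ref{add} there is a section $f=f_0+y_1^3g$ defining a hypersurface
$X\in\V$. It has the above $\delta_0$ nodes on $Y$ and $\delta-\delta_0$ nodes
outside $Z$.

\smallskip\noindent{\it Step 2.} We find an irreducible cone
$\Lambda\subset H^0(dL)$ through $f$ such that $\codim\Lambda<\delta_0$, and
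such that every member of $\Lambda$ close to $f$ has a singular point near each
of the $\delta_0$ nodes on $Y$.

\smallskip\noindent{\it Case 1: $n\ge4$.} Let $\kj:=(y_1,\dots,y_j)+\ki_Y^2$ and
$\Lambda:=H^0(\kj\otimes dL)$. By Serre vanishing, $\Lambda$ consists of the
sections $\sum_{i\le j}y_iG_i'+Q$ with $Q\in H^0(\ki_Y^2\otimes dL)$. A member
close to $f$ can be written in this way with $G_i'|_Y$ close to $G_i|_Y$. It is
singular at the common zeros of the $G_i'$ on $Y$, as required.

Let $P$ be the Hilbert polynomial of $Y$. Since
$\ki_Y/\kj\cong\bigoplus_{i>j}\ko_Y(-a_i)$, we get
\[
\codim\Lambda=P(d)+\sum_{i=j+1}^{n-j}P(d-a_i)\le(n-2\kappa+1)\,P(d).
\]
The leading term of $P(d)$ is $aD\,d^\kappa/\kappa!$. So
$\codim\Lambda<\delta_0$ for large $d$ if $n-2\kappa+1<\kappa!$.

Now let $n-2\kappa+1=\kappa!$. The Hilbert polynomial of
$\{y_1=\dots=y_{n-j-1}=0\}$ has the form
$P_1(t)=D\,t^{\kappa+1}/(\kappa+1)!+\beta\,t^\kappa/\kappa!+\cdots$, where
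$\beta$ does not depend on $a$. From $P(t)=P_1(t)-P_1(t-a)$ we obtain, for fixed
$a$,
\[
\delta_0-\kappa!\,P(d)=\kappa a\Bigl(\frac{aD}2-\beta-D\Bigr)d^{\kappa-1}
+O(d^{\kappa-2}).
\]
We fix a positive integer $a>2+2\beta/D$. Then again $\codim\Lambda<\delta_0$
for large $d$.

\smallskip\noindent{\it Case 2: $n=3$.} Here $Z$ is a smooth connected surface,
and $f|_Z=y_2^2w_2|_Z$. Let $\Lambda$ be the set of sections whose restriction
to $Z$ equals $u^2w_2|_Z$ for some $u\in H^0(Z,aL)$. For large $d$, restriction
to $Z$ is surjective in the degrees $a$ and $d$. The map $u\mapsto u^2w_2|_Z$ is
finite, with fibres $\{\pm u\}$. Hence $\Lambda$ is irreducible, and
\[
\codim\Lambda=h^0(Z,dL)-h^0(Z,aL)=\tfrac38Dd^2+O(d),\qquad
\delta_0=\tfrac12Dd^2+O(d).
\]
A member of $\Lambda$ close to $f$ has the form $y_1G'+y_2'^{\,2}w_2$, with
$y_2'$ close to $y_2$ and $G'$ close to $G_1+y_1^2g$. It is singular at the
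points $y_1=y_2'=G'=0$, as required.

\smallskip\noindent{\it Step 3.} In the notation of Proposition \ref{basic}(a),
the germ of $\P(\Lambda)$ at $X$ is contained in $\delta_0$ of the hypersurfaces
$\Delta_i$. Intersecting it with the remaining ones, we see that the codimension
of $\V$ at $X$ is at most $\codim\Lambda+\delta-\delta_0<\delta$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{S3}

Put $e:=\lfloor\eps d\rfloor$. Condition (\ref{main}) gives $e\ge1$ and
\[
\delta\le\frac{(\eps d)^{k+1}}{(k+1)!}<\frac{(e+1)^{k+1}}{(k+1)!}
\le\binom{e+k+1}{k+1}.
\]
So all subsets of members of $W$ satisfy (\ref{few}).

After replacing $W$ by a dense open subset, we may assume that $W$ is smooth and
that, for every set of indices, the Hilbert function of the corresponding
subtuple is constant on $W$. Only finitely many degrees are involved, since
$h_S(t)=|S|$ for $t\ge|S|-1$. We fix a member $\Sigma_0\in W$ and an affine
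chart $\A^N$ containing it.

\medskip\noindent{\it Step 1. A minimal subset.}
Let $\Sigma\subset\Sigma_0$ be a minimal subset with $\sigma(\Sigma)=\sigma$,
and put $\gamma:=|\Sigma|$. As $\sigma>0$, the set $\Sigma$ is not empty.

Suppose that a polynomial $G$ of degree less than $d/2$ separates a point
$p\in\Sigma$. The products of $G^2$ with polynomials of degree $\le1$ have
degree $\le d$. They vanish on $2(\Sigma\setminus\{p\})$ and have arbitrary
$1$-jets at $p$. Hence $\sigma(\Sigma\setminus\{p\})=\sigma(\Sigma)$, contrary
to the minimality. Thus every separating form has degree at least $d/2$.

A point of $\Sigma$ can be separated by a product of $\gamma-1$ linear forms.
Together with Lemma \ref{separation}, this gives
\begin{equation}\label{core}
\gamma>\frac d2,\qquad h_\Sigma(s)\le\frac{8s}d\,\gamma\quad
\text{for all }s\ge1 .
\end{equation}

\medskip\noindent{\it Step 2. The Hilbert functions of the pieces.}
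Let $\Sigma=S_1\sqcup\dots\sqcup S_r$ and $H(t)$ be as in Lemma \ref{decomp},
and put $h:=H(d)$. Recall that $e\le\eps d$ and $b\le\eps d$, and note that
$(2N+1)\eps<1$. Lemma \ref{decomp}(b) and (\ref{core}) give
\begin{equation}\label{E1}
H(e)\le h_\Sigma\bigl((N+1)e\bigr)\le8(N+1)\,\eps\gamma .
\end{equation}
Summing Lemma \ref{growth} over the $S_i$, we obtain
\begin{equation}\label{E2}
H(d+b)\le h+N\eps\gamma,\qquad
H\bigl(d-(2N+1)e\bigr)\ge h-N(2N+1)\,\eps\gamma .
\end{equation}
Since $\Sigma$ is $(d+b)$-isolated, Lemma \ref{decomp}(b) and Corollary
\ref{lower} yield
\begin{equation}\label{E3}
h\ge h_\Sigma(d)\ge\frac\gamma{k!}\Bigl(\frac{1-N\eps}{1+\eps}\Bigr)^k
\ge\frac\gamma{k!}\bigl(1-k(N+1)\eps\bigr)
\ge\frac\gamma{k!}-(N+1)\,\eps\gamma .
\end{equation}

\medskip\noindent{\it Step 3. The number of conditions.}
By Lemma \ref{decomp}(c) and (\ref{E2}),
\begin{equation}\label{conditions}
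(n+1)\gamma-\sigma=h_{2\Sigma}(d)\ge(n-k+1)\,h-nN(2N+1)\,\eps\gamma .
\end{equation}

\medskip\noindent{\it Step 4. The number of parameters.}
For each $i$ take the polynomials $F_{i,1},\dots,F_{i,n-k}$ of Lemma
\ref{decomp}(a). Add $k$ general polynomials $F_{i,n-k+1},\dots,F_{i,n}$ of
degree $\le d+b$ vanishing on $\Sigma$. Since $\Sigma$ is $(d+b)$-isolated, the
differentials of $F_{i,1},\dots,F_{i,n}$ form a basis of $T_p^*M$ at every
$p\in S_i$.

A tangent vector to $W$ at $\Sigma_0$ is a collection $v=(v_p)_{p\in\Sigma_0}$
with $v_p\in T_pM$. Its components along $S_i$ are determined by the $n$
functions
\[
\varphi_{i,j}(v):S_i\to\C,\qquad p\mapsto(dF_{i,j})_p(v_p),
\]
which depend linearly on $v$. As $W$ is smooth, $v$ is tangent to an arc in $W$,
and Lemma \ref{moving} applies to the subtuple $S_i$. So $\varphi_{i,j}(v)$ lies
in a fixed space of dimension $h_{S_i}(e)$ if $j\le n-k$, and in a fixed space
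of dimension $h_{S_i}(d+b)$ if $j>n-k$. The components of $v$ along
$\Sigma_0\setminus\Sigma$ contribute at most $n(\delta-\gamma)$ dimensions. With
(\ref{E1}) and (\ref{E2}) we conclude that
\begin{equation}\label{parameters}
\begin{split}
\dim W&\le n(\delta-\gamma)+(n-k)H(e)+kH(d+b)\\
&\le n(\delta-\gamma)+kh+n(9N+8)\,\eps\gamma .
\end{split}
\end{equation}

\medskip\noindent{\it Step 5. Comparison.}
We combine (\ref{conditions}) with (\ref{parameters}), and then use (\ref{E3}):
\begin{align*}
n\delta-\dim W-\sigma
&\ge(n-2k+1)\,h-\gamma-n(2N^2+10N+8)\,\eps\gamma\\
&\ge\Bigl(\frac{n-2k+1}{k!}-1\Bigr)\gamma-n(2N^2+11N+9)\,\eps\gamma .
\end{align*}
By (\ref{nk}), we have $\frac{n-2k+1}{k!}-1\ge\frac1{k!}\ge\frac1n$. Since
$N\le2n+1$ and $n\ge3$,
\[
2N^2+11N+9\le8n^2+30n+22\le21\,n^2 .
\]
By the choice of $\eps$ and by (\ref{core}), it follows that
\[
n\delta-\dim W-\sigma\ge\Bigl(\frac1n-21\,n^3\eps\Bigr)\gamma
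=\frac\gamma{2n}>\frac d{4n}.
\]
This proves the proposition.\qed

\section{Proof of Theorem \ref{T1}}\label{S4}

\noindent{\it Step 1.} Condition (\ref{main}) implies
$1\le\eps d\le\lfloor d/3n\rfloor$, and hence
$\delta\le\lfloor d/3n\rfloor^n$. By (\ref{nonempty}) and Proposition
\ref{basic}(b), the variety $\widetilde V^0$ is non-empty, smooth and
irreducible of dimension $\ell_d-\delta$, and it dominates $M^{(\delta)}$.

\medskip\noindent{\it Step 2.} Let $\mathcal B$ be an irreducible component of
the closed set $\tV\setminus\widetilde V^0$. Its image in $M^{(\delta)}$
contains a locally closed irreducible subvariety $W$ which is dense in this
image and on which the superabundance has a constant value $\sigma>0$. By Lemma
\ref{isolated}, the members of $W$ are $(d+b)$-isolated. The fibre of
$\mathcal B$ over $\Sigma\in W$ lies in the linear system of hypersurfaces
singular along $\Sigma$, which has dimension $\ell_d-(n+1)\delta+\sigma$. So
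Proposition \ref{key} gives
\begin{equation}\label{small}
\dim\mathcal B\le\dim W+\ell_d-(n+1)\delta+\sigma
<\ell_d-\delta-\frac d{4n}.
\end{equation}

\medskip\noindent{\it Step 3.} Every component of $\tV$ has dimension at least
$\ell_d-\delta$. By (\ref{small}), it must meet $\widetilde V^0$. Hence $\tV$ is
irreducible of dimension $\ell_d-\delta$. Since $\tV\to\V$ is a finite \'etale
covering, this proves (a).

By (a) and Proposition \ref{basic}(a), $\V$ is a local complete intersection,
and in particular it is Cohen--Macaulay. It is smooth along the image of
$\widetilde V^0$. By (\ref{small}), the complement of this image has codimension
greater than $d/4n$, and $d/4n\ge2$. Serre's criterion shows that $\V$ is
normal, which proves (b).

The first assertion of (c) is contained in Step 1. The second one holds because
the covering $\tV\to\V$, whose fibres are the orderings of the nodes, is
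connected.\qed

\end{document}
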